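\documentclass[11pt, reqno]{amsart}
\usepackage{amssymb,amsmath,fullpage}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{{\mathbb R}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\E}{{\bf E}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\se}{{\mathsf e}}
\newcommand{\pf}{\noindent{\bf Proof: }}
\newcommand{\eop}{\hfill$\blacksquare$\medskip}

\begin{document}

\title[Hydrodynamic limit of Langevin dynamics]{Hydrodynamic limit of
Langevin dynamics for Lennard--Jones particles in two and three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We study Newtonian particles on a torus of dimension two or three which
interact through a potential of Lennard--Jones type and are coupled to a heat
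bath by friction and noise. We prove that under diffusive scaling their density
converges to the unique weak solution of $\partial_\tau\rho=\Delta P(\rho)$,
where $P$ is the thermodynamic pressure, and that their current obeys Darcy's
law. The result holds at all temperatures and densities, for all times, and for
initial laws with entropy of the order of the volume. Phase transitions are
allowed. Olla and Varadhan proved such a limit for repulsive potentials in one
dimension. In higher dimensions the difficulty is that the stress may
concentrate on thin chains of particles. We exclude this by carrying the
coercivity identity for Gibbs measures over to non-equilibrium laws for which
only the Fisher information in the velocities is controlled. The identity makes
the stress tensor elliptic. A monotonicity argument along the heat flow then
gives both uniform integrability and the two-block estimate.
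\end{abstract}

\maketitle

\section{Introduction}

Langevin dynamics is Newton's law of motion for particles in contact with a
heat bath. For $N$ particles of unit mass on the torus
$\T_L=(\R/L{\mathbb Z})^d$ it reads
\begin{equation}\label{sde}
dx_i=p_i\,du,\qquad
dp_i=-\sum_{j\ne i}\nabla\phi_L(x_i-x_j)\,du-\lambda p_i\,du
+\sqrt{2\lambda/\beta}\,dB_i .
\end{equation}
Here $\phi_L$ is the periodization of a pair potential $\phi$, $\lambda>0$ is
the friction, $\beta>0$ is the inverse temperature, and the $B_i$ are
independent Brownian motions. With the Lennard--Jones potential, \eqref{sde} is
a basic model of a simple fluid at fixed temperature. In probability theory it
is also known as a system of interacting Ornstein--Uhlenbeck processes.

The only conserved quantity is the number of particles. If $N$ is of order
$L^d$, one therefore expects that on the length scale $L$ and the time scale
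$u=L^2\tau$ the density solves
\begin{equation}\label{pde}
\lambda\,\partial_\tau\rho=\Delta P(\rho),
\end{equation}
where $P$ is the equilibrium pressure at inverse temperature $\beta$. The
potential is not weakened as $L\to\infty$. On an interval of densities where
two phases coexist, $P$ is constant and \eqref{pde} is a Stefan problem.

In one dimension, S.~Olla and S.~R.~S.~Varadhan \cite{OV91} derived \eqref{pde}
from \eqref{sde} for repulsive potentials of finite range. They built on the
entropy method of \cite{GPV88} and on Varadhan's treatment \cite{Va91} of the
overdamped dynamics, in which there are no velocities. C.~Tremoulet \cite{Tr02}
treated \eqref{sde} in higher dimensions by the relative entropy method of
H.-T.~Yau \cite{Ya91}. That method requires a smooth solution, initial laws
close to local equilibrium, and densities away from phase transitions.
P.~Butt\`a and J.~L.~Lebowitz \cite{BL99} had applied it to the overdamped
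dynamics. For the latter, K.~Uchiyama \cite{Uc00} proved a virial theorem for
general potentials and obtained the limit under an additional unproved
hypothesis on the process, see also \cite{FLR20}. To our knowledge, the theorem
of Olla and Varadhan has not been extended to $d\ge2$ without the restrictions
of the relative entropy method. We obtain such an extension for $d=2,3$ and
potentials of Lennard--Jones type, see Theorem \ref{main}.

The obstacle is the following. The current is the divergence of a stress
tensor, and entropy bounds the stress only in $L^1$. In one dimension, balance
of forces makes the stress nearly constant in space. For $d\ge2$ it does not: a
straight chain of strongly compressed particles which winds around the torus is
in mechanical equilibrium and can carry a positive fraction of the total
stress. A proof has to use the fact that such a chain buckles.

Our tool is the coercivity identity for Gibbs measures of M.~Grothaus,
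Yu.~G.~Kondratiev, E.~Lytvynov and M.~R\"ockner \cite[Appendix B]{GKLR03}. They
wrote the squared norm of the generator of the overdamped dynamics in terms of
the Hessian of the energy, and used this to study equilibrium fluctuations. We
use such an identity in the opposite direction. Since a square is non-negative,
the Hessian cannot be very negative on average. For a repulsive core this
forces a comparable stress across a chain whenever there is a large stress
along it, see Theorem \ref{ell}.

The identity rests on integration by parts in the positions, whereas the
entropy production of \eqref{sde} controls derivatives in the velocities only.
Passing from one to the other, as in \cite{OV91}, creates an error. We can
control it for particles whose energy is much smaller than $L^2$. In
Proposition \ref{close} we show, with a multiplier of Morawetz type \cite{Mo68}
attached to each close pair, that energies above $L^{d-1-\alpha_0}$ are
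negligible for some $\alpha_0>0$. The two ranges overlap when $d\le3$.

It is known that positivity or a constraint on the direction of a matrix field,
together with a bound on its divergence, limits concentration. See D.~Serre
\cite{Se18} and G.~De~Philippis and F.~Rindler \cite{DR16}. L.~Gennaioli and
F.~Rindler \cite{GR26} use the heat flow to study concentrations under such
constraints. For our random stress, ellipticity and balance of forces hold only
after smoothing and up to errors. Proposition \ref{heat} is an estimate along
the heat flow which tolerates these errors. It yields an $L\log L$ bound, and
later the two-block estimate. Local equilibrium is identified through the
description of canonical Gibbs measures by integration by parts, for which see
\cite{AKR98}.

In summary, the following is proved for $d=2,3$:
\begin{itemize}
\item The smoothed non-equilibrium stress is uniformly elliptic up to a
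polynomially small error.
\item The local potential energy is uniformly integrable in the space-time
average.
\item The density converges to the solution of \eqref{pde}, and the current to
$-\lambda^{-1}\nabla P(\rho)$. Neither uniqueness of Gibbs states nor
smoothness of the solution is assumed.
\end{itemize}
Singular cores, attraction and infinite range are allowed. Hard cores and
dimensions $d\ge4$ are not covered.

\section{Potentials of Lennard--Jones type and their pressure}

Throughout, $d\in\{2,3\}$, and $L$ is large and tends to infinity along a
sequence. By a change of units we take $\lambda=\beta=1$. The positive
constants $c,C,\alpha$ may change from line to line. They do not depend on $L$,
on the configuration, or on the smoothing parameters. We write
$\langle z\rangle=(1+|z|^2)^{1/2}$ and use the Hilbert--Schmidt norm for
matrices. Kernels on $\R^d$ are periodized when used on a torus.

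\subsection{Local energies}

Let $\phi(z)=V(|z|)$ with $V\in C^3((0,\infty))$. We impose two conditions.

\begin{description}
\item[(RC)] ({\it repulsive core}) There exist $s>d$ and $r_*\in(0,1]$ such
that $V(r)\ge cr^{-s}$ and $-V'(r)\ge cr^{-s-1}$ for $r\le r_*$.
\item[(DB)] ({\it derivative bounds}) There exists $\kappa\in(0,s-d]$ such that
\[
|z|^j|V^{(j)}(|z|)|\le Cm(z),\quad 0\le j\le3,\qquad
m(z):=|z|^{-s}\langle z\rangle^{s-d-\kappa}.
\]
\end{description}
The Lennard--Jones potential $ar^{-12}-br^{-6}$, $a,b>0$, satisfies them with
$s=12$ and $\kappa=6-d$. We set $\gamma:=1+s/d>2$ and let $k$ be the
probability density proportional to $\langle z\rangle^{-d-\kappa}$.

Let $x_1,\dots,x_N\in\T_L$ be distinct. A {\it bond} from $i$ to $j\ne i$ is a
vector $z\in\R^d$ with $x_i+z=x_j$ in $\T_L$. It is {\it short} if $|z|\le r_*$
and {\it long} otherwise. Let $\mathcal Z_i$ be the set of all bonds from $i$.
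Define
\begin{gather*}
H:=\frac12\sum_i\sum_{z\in\mathcal Z_i}\phi(z),\qquad
e_i:=1+\sum_{z\in\mathcal Z_i}m(z),\qquad W:=\sum_ie_i,\\
\ell_i:=e_i^{-1/s},\qquad r_i:=r_*\wedge\min_{z\in\mathcal Z_i}|z| .
\end{gather*}
Then $\ell_i\le1\wedge|z|$ for all $z\in\mathcal Z_i$. Let $n(y)$ be the number
of particles within distance $1$ of $y$. Since $m\le C(|z|^{-s}+k)$ and $s>d$,
we have the packing bound
\begin{equation}\label{pack}
\sum_{z\in Z}m(z)\le C\ell^{-s}\quad\text{if $0\notin Z$ and $Z\cup\{0\}$ is
$\ell$-separated, }\ell\le1 .
\end{equation}

A {\it weight} is a function $q=k*\nu$, where $\nu$ is a finite positive
measure on $\T_L$. We write $q_i=q(x_i)$. Every weight satisfies
\begin{equation}\label{weight}
|\nabla q|\le Cq,\qquad \int_{\R^d}q(y+\theta z)k(z)\,dz\le Cq(y),
\quad|\theta|\le1 .
\end{equation}
It suffices to check this for $q=k$ on $\R^d$. For the second bound and
$|y|\ge1$, split the integral at $|\theta z|=|y|/2$ and use
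$|\theta|^{-d}k(w/\theta)\le C|w|^{-d-\kappa}$.

The next lemma is a weighted form of the classical stability argument for these
potentials, cf.~\cite[Section 3.2]{Ru69}.

\begin{lemma}\label{geo}
For every weight $q$, $\theta\in[0,1]$ and $\epsilon>0$,
\begin{gather}
\int qn^\gamma\le C\sum_iq_ir_i^{-s},\qquad
c\sum_iq_ie_i\le\sum_iq_ir_i^{-s}\le C\sum_iq_ie_i,\label{g1}\\
\sum_iq_i+\sum_i\sum_{z\in\mathcal Z_i}k(z)q(x_i+\theta z)\le C\int qn^2
\le\epsilon\sum_iq_ie_i+C_\epsilon\int q,\label{g2}\\
cW-CN\le H\le CW.\label{g3}
\end{gather}
With $q=1$, \eqref{g1} and \eqref{g3} also hold for finite configurations in
$\R^d$.
\end{lemma}

\pf The balls $B(x_i,r_i/2)$ are disjoint, so $\sum_{|x_i-y|\le1}r_i^d\le C$.
H\"older's inequality gives $n(y)^\gamma\le C\sum_{|x_i-y|\le1}r_i^{-s}$, and
the first bound follows. The double sum in \eqref{g2} is at most
$C\iint n(y)n(y+z)k(z)q(y+\theta z)\,dz\,dy$. By $2ab\le a^2+b^2$ and
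\eqref{weight} this is at most $C\int qn^2$. Also $\sum q_i\le C\int qn$, and
$n\le n^2\le n^\gamma$.

In particular the long bonds contribute at most $C\sum q_ir_i^{-s}$ to
$\sum q_ie_i$. Charge each short bond to an endpoint $i$ with the smaller value
of $r_i$. The particles $j$ with $r_j\ge r_i$ are $r_i$-separated, so by
\eqref{pack} the charge of $i$ is at most $Cr_i^{-s}$. Together with
$r_i^{-s}\le Ce_i$ this proves \eqref{g1}. The remaining assertions follow from
$n^2\le\epsilon n^\gamma+C_\epsilon(1\wedge n)$ and $cm-Ck\le\phi\le Cm$.
\eop

\subsection{Stress tensor}

The stress is the symmetric matrix-valued measure $\sigma=\sum_i\sigma_i$,
where
\[
\sigma_i:=I\delta_{x_i}-\frac12\sum_{z\in\mathcal Z_i}
z\otimes\nabla\phi(z)\int_0^1\delta_{x_i+\theta z}\,d\theta .
\]
For a smooth vector field $v$ on $\T_L$ we put
$\partial_v:=\sum_iv(x_i)\cdot\nabla_{x_i}$. Then
\[
B_v:=\int\nabla v:d\sigma=\sum_i\dv v(x_i)-\partial_vH .
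\]
Let $A$ be the contribution of the short bonds to $\sigma$. By (RC) it is
positive semi-definite. Lemma \ref{geo} gives, for every weight $q$,
\begin{equation}\label{st}
\begin{gathered}
\int q\,d|\sigma|\le C\sum_iq_ie_i,\qquad
\int q\,d|\sigma-A|\le\epsilon\sum_iq_ie_i+C_\epsilon\int q,\\
\int q\,d\tr A\ge c\sum_iq_ie_i-C\int q .
\end{gathered}
\end{equation}

Let $\Gamma_t$ be the kernel of $e^{t\Delta}$ and let $q_t:=k*\Gamma_t$,
$q_0:=k$. For $1\le t\le L^2$ we have $q_t\le Ct^{-d/2}$ and
$|\nabla^jq_t|\le Ct^{-j/2}q_{2t}$, $j\le2$. We define
\[
\se_t(y):=\sum_iq_t(y-x_i)e_i,\qquad S_t:=q_t*\sigma+K_0I .
\]
The constant $K_0$ is fixed so large that Theorem \ref{ell} below holds and
that, by \eqref{st},
\begin{equation}\label{cone}
c(1+\se_t)\le\tr S_t\le\sqrt d\,|S_t|\le C(1+\se_t).
\end{equation}

\subsection{Pressure and virial theorem}

For $y\in(\R^d)^n$ let $H(y)$ and $W(y)$ be defined without periodization, and
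put
\[
\Sigma(y):=nI-\sum_{i<j}(y_i-y_j)\otimes\nabla\phi(y_i-y_j),\qquad
Z(D,n):=\frac1{n!}\int_{D^n}e^{-H(y)}\,dy .
\]
By \eqref{g3} and (DB) the potential is stable and tempered. We use the
existence of the thermodynamic limit, \cite{Fi64} and
\cite[Section 3.4]{Ru69}, in the following form. There is a finite convex
function $F$ on $(0,\infty)$ such that, for every parallelepiped $D$,
\begin{equation}\label{tl}
-|RD|^{-1}\log Z(RD,n)\to F(\rho)\quad\text{as }R\to\infty,\ n/|RD|\to\rho>0 .
\end{equation}

Let $\Lambda_R:=(-R/2,R/2)^d$. For a locally finite set
$\omega\subset\R^d\setminus\Lambda_R$ define
\[
\Theta(\omega):=R^{-d}\int_{\Lambda_R}\Big(\sum_{x\in\omega}k(y-x)\Big)^2dy .
\]
If $\Theta(\omega)<\infty$, let $\nu_{R,n,\omega}$ be the probability measure
on $\Lambda_R^n$ with density proportional to $e^{-H-U_\omega}$, where
$U_\omega(y):=\sum_i\sum_{x\in\omega}\phi(y_i-x)$.

\begin{proposition}\label{vir}
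{\rm (i)} $F$ is continuously differentiable. The pressure
$P(\rho):=\rho F'(\rho)-F(\rho)$, $P(0):=0$, is continuous and non-decreasing
on $[0,\infty)$, and $c\rho^\gamma-C\le P(\rho)\le C(1+\rho^\gamma)$.

\noindent{\rm (ii)} Let $R\to\infty$, $n/R^d\to\rho\in[0,\infty)$ and
$\Theta(\omega)\to0$. Then for all $M,\eta>0$
\[
\nu_{R,n,\omega}\big(W\le MR^d,\ |R^{-d}\Sigma-P(\rho)I|\ge\eta\big)\to0 .
\]
\end{proposition}

Statements of this kind are known, see \cite{Ru70}, \cite{Va91} and
\cite{Uc00}. The version stated here is proved in Appendix \ref{appA}.

\section{Scaling of the dynamics and the averaged process}

The generator of \eqref{sde} is
\[
\mathcal L=\mathcal A+\Delta_p-p\cdot\nabla_p,\qquad
\mathcal A:=p\cdot\nabla_x-\nabla H\cdot\nabla_p .
\]
The total energy $\mathcal H=H+|p|^2/2$ has compact sublevel sets in the phase
space of distinct particles, and
\begin{equation}\label{energy}
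d\mathcal H=(Nd-|p|^2)\,du+\sqrt2\,p\cdot dB .
\end{equation}
Hence \eqref{sde} has a unique global solution from every initial point. The
probability measure $\mu\propto e^{-\mathcal H}dx\,dp$ is invariant.

Fix $T>0$. For $\tau\in[0,T]$ and smooth vector fields $v$ on $\T_1$, the scaled
density and the scaled integrated current are
\[
\pi^L_\tau:=L^{-d}\sum_i\delta_{x_i(L^2\tau)/L},\qquad
\mathcal J^L_\tau(v):=L^{-d-1}\int_0^{L^2\tau}\sum_iv(x_i/L)\cdot p_i\,du .
\]
A {\it weak solution} of \eqref{pde} with initial value $\rho_0$ is a weakly
continuous path $(\pi_\tau)_{\tau\le T}$ of finite positive measures on $\T_1$
such that $\pi_\tau=\rho_\tau\,dx$ for a.e.~$\tau$,
$\rho\in L^\gamma([0,T]\times\T_1)$, and
\[
\langle\psi,\pi_\tau\rangle=\int\psi\rho_0+\int_0^\tau\!\!\int P(\rho)\Delta\psi,
\qquad\psi\in C^\infty(\T_1),\quad\tau\le T .
\]

\begin{theorem}\label{main}
Let $d\in\{2,3\}$ and let $\phi$ satisfy {\rm (RC)} and {\rm (DB)}. Suppose
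that the initial laws $f_0\mu$ satisfy $\int f_0\log f_0\,d\mu\le CL^d$ and
that $\pi_0^L$ converges weakly, in probability, to a deterministic non-zero
measure $\rho_0\,dx$. Then $\rho_0\in L^\gamma$, and \eqref{pde} has exactly
one weak solution $\pi=\rho\,dx$ with initial value $\rho_0$. For all
$\psi\in C(\T_1)$ and all smooth $v$,
\[
\sup_{\tau\le T}\big|\langle\psi,\pi^L_\tau-\pi_\tau\rangle\big|\to0,\qquad
\sup_{\tau\le T}\Big|\mathcal J_\tau^L(v)-\int_0^\tau\!\!\int P(\rho)\dv v\Big|\to0
\]
in probability as $L\to\infty$.
\end{theorem}

\begin{remark}{\rm The initial law need not be close to local equilibrium. For
example, any bounded profile $\rho_0$ can be realized by placing the particles,
in random order, uniformly in balls of a small fixed radius separated by a
small fixed distance, with independent Gaussian velocities of any fixed
temperature.}
\end{remark}

The proof is completed in Section \ref{conv}. Note that $N\asymp L^d$. We may
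assume that $f_0\le e^{ML^d}$ for some constant $M$. Indeed, by Markov's
inequality this event has probability at least $1-C/M$. Conditioning on it
preserves the hypotheses, and we let $M\to\infty$ at the end.

By invariance of $\mu$, the same bound then holds at all times. Placing the
particles near a grid shows that $L^{-dN}\int e^{-H}dx\ge e^{-CL^d}$. Hence, by
\eqref{g3}, there is $M_1$ such that at every time
\begin{equation}\label{tail}
{\mathbb P}(W+|p|^2>bL^d)\le e^{-cbL^d},\qquad b\ge M_1 .
\end{equation}
We put $\mathcal G:=\{W\le M_1L^d\}$.

The {\it averaged process} $(x(u),p(u))_{0\le u\le1}$ is obtained by starting
the clock at an independent uniform time in $[0,TL^2]$ and translating all
positions by an independent uniform element of $\T_L$. Its expectation is
denoted by $\E$. Unless indicated otherwise, observables are taken at $u=0$ and
fields at $y=0$. All one-time estimates below hold at each $u\in[0,1]$, with
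the same proofs and constants. For translation invariant observables $Y_i$ we
constantly use
\[
\E\sum_ig(x_i)Y_i=L^{-d}\Big(\int g\Big)\E\sum_iY_i .
\]
In the same way, $\E|g*\sigma|\le C\|g\|_1$.

A function is called {\it tempered} if it is bounded by a polynomial in $W$ and
$|p|$. We write $\Psi(b):=(-1)\vee b\wedge1$ and $\Psi_+:=\Psi\vee0$.

\begin{lemma}\label{ibp}
There is a translation invariant random vector $\zeta=(\zeta_i)_{i\le N}$ with
$\E|\zeta|^2\le CL^{d-2}$ which has the following properties.

\noindent{\rm (i)} If $Y(x,p)\in\R^{dN}$ is measurable and locally Lipschitz in
$p$, and $Y$, $\nabla_pY$ are tempered, then
\begin{equation}\label{ip}
\E[p\cdot Y]=\E[\dv_pY+\zeta\cdot Y].
\end{equation}
If $Y$ depends only on $x$, then
\begin{equation}\label{sq}
\E(p\cdot Y)^2\le2\E|Y|^2+\E(\zeta\cdot Y)^2 .
\end{equation}

\noindent{\rm (ii)} If $\mathfrak h(p_i)$ is an entry of $p_i$ or of
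$p_i\otimes p_i-I$, then for bounded $g$
\begin{equation}\label{herm}
\E\Big|\sum_ig(x_i)\mathfrak h(p_i)\Big|\le C\big(\|g\|_2+L^{-1}\|g\|_1\big).
\end{equation}

\noindent{\rm (iii)} Let $X(x)\in\R^{dN}$ be locally Lipschitz, with $X$ and
$\nabla X$ tempered. Put $\partial_\zeta:=\sum_j\zeta_j\cdot\nabla_{x_j}$. Then
\begin{align}
\E\,\mathcal A(p\cdot X)&=\E[\zeta\cdot X]+\mathfrak b(X),\label{dyn}\\
\E[\dv X-X\cdot\nabla H]&=\E[\zeta\cdot X]-\E[p\cdot\partial_\zeta X]
+\mathfrak b(X).\label{ix}
\end{align}
Here $|\mathfrak b(X)|$ is at most $CL^{-2}$ times the supremum over all times
of the mean of $|p\cdot X|$ for the randomly translated process.
\end{lemma}

\pf Let $f_u$ be the density at time $u$ with respect to $\mu$. The standard
entropy production inequality is
\[
\int_0^\infty\!\!\int\frac{|\nabla_pf_u|^2}{f_u}\,d\mu\,du
\le\int f_0\log f_0\,d\mu .
\]
The singularity of $\phi$ does not affect it. One may alternate short steps of
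the Hamiltonian flow, which preserves the entropy, with steps of the
Ornstein--Uhlenbeck semigroup in $p$, which dissipates it at the stated rate.
This scheme converges in law, because the coefficients are locally Lipschitz
and $\mathcal H$ is a Lyapunov function for both steps. The Fisher information
is convex and weakly lower semicontinuous, so the inequality passes to the
limit.

Let $f$ be the density of the averaged process and $\zeta:=\nabla_p\log f$. By
convexity $\E|\zeta|^2\le CL^{d-2}$, and \eqref{ip} is Gaussian integration by
parts. Applied to $(p\cdot Y)Y$ it gives
$\E(p\cdot Y)^2=\E|Y|^2+\E(p\cdot Y)(\zeta\cdot Y)$, which implies \eqref{sq}.

For (ii), write $\mathfrak h(p_i)=p_i\cdot\theta(p_i)-\dv\theta(p_i)$ with
$\theta$ affine, and let $U$ be the sum in \eqref{herm}. Take
$Y_i=g(x_i)\theta(p_i)\Psi(U/\delta)$ in \eqref{ip}. This gives
\[
\E|U|\le\delta+\E[U\Psi(U/\delta)]
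\le\delta+C\delta^{-1}\|g\|_2^2+CL^{-1}\|g\|_1,
\]
and we choose $\delta=\|g\|_2$.

Finally, $\mathcal L(p\cdot X)=\mathcal A(p\cdot X)-p\cdot X$. Dynkin's formula
over a time interval of length $TL^2$ and \eqref{ip} give \eqref{dyn}. The
stated class of $X$ is reached by cutoff and mollification, since the densities
are bounded. Applying \eqref{ip} with $Y_j=\nabla_{x_j}(p\cdot X)$ turns
\eqref{dyn} into \eqref{ix}.
\eop

By \eqref{tail}, a quantity bounded by $1+|\zeta|$ times a polynomial in $L$,
$W$ and $|p|$ has a mean on $\mathcal G^c$ which is smaller than any power of
$L^{-1}$. We drop such terms without further comment.

\section{Coercivity away from equilibrium}

\subsection{Particles of very high energy}

The following estimate is proved in Appendix \ref{appB}.

\begin{proposition}\label{close}
Let $\alpha_0:=(d-1)/(16s+2)$ and $E_*:=L^{d-1-\alpha_0}$. Then
\[
\E\sum_ie_i\big(1\wedge e_i/E_*\big)\le CL^{d-\alpha_0}.
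\]
\end{proposition}

Since $d\le3$, we have $\sqrt{E_*}/L\le L^{-\alpha_0/2}$. For $j\ne i$ let
$m_{ij}$ be the sum of $m(z)$ over the bonds from $i$ to $j$, and let
$m_{ii}:=e_i$. Put
\[
Z_i^2:=e_i^{-1}\sum_jm_{ij}|\zeta_j|^2,\qquad\text{so that}\qquad
\sum_jm_{ij}|\zeta_j|\le2e_iZ_i .
\]
A particle with $e_i\le K$ is at distance at least $K^{-1/s}$ from all others.
By \eqref{pack}, $\sum_{i:e_i\le K}m_{ij}\le CK$ for every $j$. This and
\eqref{sq} give
\begin{equation}\label{schur}
\E\sum_{e_i\le K}e_iZ_i^2\le CKL^{d-2},\qquad
\E\sum_{e_i\le2E_*}e_i|p_i|^2\le C(L^d+E_*L^{d-2})\le CL^d .
\end{equation}

\subsection{Ellipticity of the stress}

\begin{theorem}\label{ell}
If $K_0$ is large enough, then for $1\le t\le L^2$ there is a random variable
$D_t\ge0$ such that
\[
S_t\ge\big(c(1+\se_t)-D_t\big)I,\qquad\E D_t\le Ct^{-\alpha}.
\]
\end{theorem}

\begin{remark}{\rm Fix a unit vector $\xi$ and put
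$\partial_i:=\xi\cdot\nabla_{x_i}$, $b_i:=-\partial_iH$. For every function $U$
of the positions,
\begin{equation}\label{coer}
\partial_i(U^2b_i)+U^2b_i^2=(\partial_iU+Ub_i)^2-(\partial_iU)^2
-U^2\partial_i^2H .
\end{equation}
The left hand side has mean zero under $\mu$. This gives the one-particle
coercivity identity which underlies \cite[Theorem B.1]{GKLR03}. Under $\E$ we
estimate the left hand side by \eqref{ix}.}
\end{remark}

\pf Let $q=q_t$ and $g_i:=-\ell_i^2\partial_i^2H-C_*$, with a constant $C_*$
chosen below. From (DB) and $\ell_i\le1\wedge|z|$ we get, for all $i,j$,
\begin{equation}\label{der}
|g_i|+\ell_i|b_i|\le Ce_i,\qquad
\ell_i|\nabla_{x_j}e_i|+\ell_i|\nabla_{x_j}g_i|+\ell_i^2|\nabla_{x_j}b_i|
\le Cm_{ij}.
\end{equation}

{\it Step 1.} Let $w_i(x)\in[0,1]$ be locally Lipschitz functions with tempered
gradients which vanish for $e_i>2E_*$. We claim that
\begin{equation}\label{key}
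\E\sum_iq_iw_i^2g_i\le C\frac{\sqrt{E_*}}L
+C\,\E\sum_iq_i\Big(\ell_i^2|\nabla_{x_i}w_i|^2
+e_i\ell_i|p_i||\partial_\zeta w_i|\Big).
\end{equation}
Take $U_i=\sqrt{q_i}\,\ell_iw_i$ and $X_i=U_i^2b_i\xi$. Since
$|\nabla_{x_i}\ell_i|\le C$ and $|\nabla q|\le Cq$, we can fix $C_*$ such that
$(\partial_iU_i)^2\le C_*q_iw_i^2+2q_i\ell_i^2|\nabla_{x_i}w_i|^2$. Dropping
the first square on the right of \eqref{coer}, we obtain
\[
\dv X-X\cdot\nabla H\ge\sum_iq_i\big(w_i^2g_i-2\ell_i^2|\nabla_{x_i}w_i|^2\big).
\]
By \eqref{der}, $|X_i|\le Cq_ie_i$ and
$|\partial_\zeta X_i|\le Cq_ie_i(Z_i+\ell_i|\partial_\zeta w_i|)$. Both vanish
for $e_i>2E_*$. By \eqref{schur} and the Cauchy--Schwarz inequality,
\begin{equation}\label{cs}
\E\sum_{e_i\le2E_*}q_ie_i(1+|p_i|)Z_i\le C\sqrt{E_*}/L .
\end{equation}
Also $|p\cdot X|\le C\sqrt{E_*}\sum q_i(e_i+|p_i|^2)$, so that
$|\mathfrak b(X)|\le C\sqrt{E_*}/L^2$. Now \eqref{ix} gives \eqref{key}.

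{\it Step 2.} We show that $G_\xi:=\sum_iq_ig_i$ satisfies
\begin{equation}\label{Gplus}
\E(G_\xi)_+\le Ct^{-\alpha}.
\end{equation}
Let $K:=t^{1/12}\le E_*/2$ and $\delta\in(0,1]$. Choose smooth non-negative
functions with $\chi_1^2+\chi_2^2+\chi_3^2=1$, supported in $[0,2K]$,
$[K,2E_*]$ and $[E_*,\infty)$ respectively, such that
$|\chi_a'(e)|\le Ce^{-1}1_{e\ge K}$. Put $G_a:=\sum_iq_i\chi_a(e_i)^2g_i$. By
Proposition \ref{close}, $\E|G_3|\le CL^{-\alpha_0}$.

For $G_2$ we test each particle separately, with
$w_i=\chi_2(e_i)\Psi_+(g_i/(\delta e_i))$. Then
$\chi_2(e_i)^2(g_i)_+\le w_i^2g_i+\delta e_i$. By \eqref{der},
$\ell_i|\nabla_{x_i}w_i|\le C\delta^{-1}1_{e_i\ge K}$ and
$\ell_i|\partial_\zeta w_i|\le C\delta^{-1}Z_i$. Since
$\E\sum q_i1_{e_i\ge K}\le C/K$, \eqref{key} and \eqref{cs} give
\[
\E(G_2)_+\le C\big(\delta+\delta^{-2}K^{-1}+\delta^{-1}\sqrt{E_*}/L\big).
\]

For $G_1$ we use $w_i=\chi_1(e_i)\Psi_+(G_1/\delta)$, so that
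$\sum q_iw_i^2g_i\ge(G_1)_+-\delta$. Let $\sum'$ denote the sum over the
particles with $e_i\le2K$. They are $(2K)^{-1/s}$-separated, hence
$\sum'q_ie_i\le CK^2$. For such a particle $i$, \eqref{der} gives
\[
|\nabla_{x_i}G_1|\le CK^2\|q\|_\infty\le CK^2/t,\qquad\text{and}\qquad
|\partial_\zeta G_1|\le CK^{1/2}{\sum_j}'q_je_jZ_j .
\]
By the Cauchy--Schwarz inequality and \eqref{schur},
\[
\E\Big({\sum_i}'q_ie_i|p_i|\Big)\Big({\sum_j}'q_je_jZ_j\Big)\le CK^{5/2}/L .
\]
The derivatives of $\chi_1(e_i)$ are treated as in the case of $G_2$. Thus
\[
\E(G_1)_+\le C\big(\delta+K^{-1}+\sqrt{E_*}/L+\delta^{-2}K^4t^{-2}
+\delta^{-1}K^3/L\big).
\]
As $L\ge\sqrt t$, taking for $\delta$ a small negative power of $t$ proves
\eqref{Gplus}.

{\it Step 3.} If a short bond $z$ of length $r$ makes the angle $\vartheta$
with $\xi$, then
\[
-\xi\cdot\nabla^2\phi(z)\xi=-V''(r)\cos^2\vartheta-\frac{V'(r)}r\sin^2\vartheta
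\ge r^{-s-2}(c-C\cos^2\vartheta).
\]
For long bonds $|\nabla^2\phi|\le Ck$. Using $\ell_i\le r$ and \eqref{g2}, we
get
\[
G_\xi\ge c\sum_iq_i\ell_i^2r_i^{-s-2}-C\,\xi\cdot(q*A)\xi-\epsilon\se_t-C_\epsilon .
\]
By \eqref{g1} and H\"older's inequality,
\[
c\,\se_t\le\sum_iq_ir_i^{-s}
\le\Big(\sum_iq_i\ell_i^2r_i^{-s-2}\Big)^{s/(s+2)}\se_t^{2/(s+2)},
\]
so $\sum q_i\ell_i^2r_i^{-s-2}\ge c\,\se_t$. With \eqref{st} and small
$\epsilon$ we conclude that
\[
\xi\cdot(q*\sigma)\xi\ge c\,\se_t-C-C(G_\xi)_+ .
\]
The constants do not depend on $K_0$. Since $|q*\sigma|\le C\se_t$, it suffices
to use this for $\xi$ in a fixed finite net of the unit sphere. We take
$D_t:=C\sum_\xi(G_\xi)_+$, where $\xi$ runs through the net.
\eop

\subsection{Balance of forces}

A bar denotes the average over the times $u\in[0,1]$.

\begin{proposition}\label{bal}
For $1\le t\le L^2$ we have
$\sqrt t\,\E|\dv\bar S_t|\le C(t^{-\alpha}+\sqrt t/L)$.
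\end{proposition}

\pf Let $v=q_t\xi$ with $|\xi|=1$, so that $B_v=-\xi\cdot\dv S_t$. Put
$J:=\sum_iv(x_i)\cdot p_i$.

{\it The case $d=3$.} By It\^o's formula,
\[
\bar B_v=J(1)-J(0)+\bar J-\int_0^1\sum_i\nabla v(x_i):(p_i\otimes p_i-I)\,du
-\sqrt2\int_0^1\sum_iv(x_i)\cdot dB_i .
\]
By \eqref{herm} and It\^o's isometry,
$\E|\bar B_v|\le C(\|q_t\|_2+L^{-1})\le C(t^{-3/4}+L^{-1})$.

{\it The case $d=2$.} Here $\|q_t\|_2$ is not small enough. We bound $B_v$ at a
fixed time, by a truncated form of the equilibrium identity
$\int B_v^2\,d\mu=-\int\partial_vB_v\,d\mu$. Define
\begin{gather*}
\chi_i:=(1\wedge E_*/e_i)^2,\qquad
\hat\sigma_i:=\delta_{x_i}+\sum_{z\in\mathcal Z_i}m(z)\int_0^1\delta_{x_i+\theta z}\,d\theta,\\
B^*:=\sum_i\chi_i\int\nabla v:d\sigma_i,\qquad
\Upsilon:=1+\sum_iq_t(x_i)+\sum_i\chi_i\int q_{2t}\,d\hat\sigma_i .
\end{gather*}
The measure $\hat\sigma_i$ has mass $e_i$, and $|\sigma_i|\le C\hat\sigma_i$.
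Thus $\E\Upsilon\le C$, and Proposition \ref{close} gives
$\sqrt t\,\E|B_v-B^*|\le CL^{-\alpha_0}$. Let $\delta\in(0,1]$ and
$w:=\Psi(\sqrt tB^*/(\delta\Upsilon))$. Then
\[
|B_v|\le wB_v+2|B_v-B^*|+\delta\Upsilon/\sqrt t,\qquad
|\partial w|\le(\delta\Upsilon)^{-1}\big(\sqrt t\,|\partial B^*|+|\partial\Upsilon|\big)
\]
for every directional derivative $\partial$. Formula \eqref{ix} with
$X_i=wv(x_i)$ gives
\[
\E[wB_v]\le\E|\partial_vw|+\E|J\,\partial_\zeta w|+C/L .
\]

Under $\partial_v$, a bond $z$ changes at rate at most
$\|\nabla v\|_\infty|z|\le Ct^{-3/2}|z|$, and the points $x_i+\theta z$ move at
speed at most $C/t$. Each derivative of a kernel gains a factor $t^{-1/2}$ in
$L^1$. Since $\Upsilon\ge1$, it follows that
$\E|\partial_vw|\le C\delta^{-1}t^{-3/2}$.

Next, $|\partial_\zeta\chi_i|\le C\chi_iZ_i/\ell_i$. So a bond $z$ from $i$ to
$j$ contributes to $\sqrt t\,|\partial_\zeta B^*|+|\partial_\zeta\Upsilon|$ at
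most $C(Z_i+|\zeta_j|)/\ell_i$ times its contribution to $\Upsilon$. The
one-particle terms obey the same bound without $\zeta_j$. The Cauchy--Schwarz
inequality gives $|\partial_\zeta w|\le C\delta^{-1}(Q/\Upsilon)^{1/2}$ with a
random variable $Q$ such that
\[
\E Q\le CL^{-2}\,\E\sum_i\big(|\zeta_i|^2+\chi_ie_i^{1+2/s}Z_i^2\big)
\le CE_*^{1+2/s}L^{-2}\le CL^{2/s-1}.
\]
Here we summed \eqref{schur} over dyadic values $K\ge E_*$, using $s>2$. By
\eqref{sq}, $\E[J^2/\Upsilon]\le C(t^{-1}+L^{-2})\le C/t$. Altogether,
\[
\sqrt t\,\E|B_v|\le C\big(\delta+L^{-\alpha_0}+\delta^{-1}t^{-1}
+\delta^{-1}L^{1/s-1/2}+\sqrt t/L\big).
\]
We take for $\delta$ a small negative power of $t$ and average over $u$.
\eop

\section{Uniform integrability of the energy}

\subsection{Monotonicity along the heat flow}

Put $a_t:=\tr\bar S_t\ge c$. Both $\bar S_t$ and $a_t$ solve the heat equation
on $\T_L$ in the variable $t$. In particular, $\E a_t\le C$ does not depend on
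$t$.

\begin{proposition}\label{heat}
For $1\le t_0\le t_1\le L^2$,
\begin{equation}\label{ent}
\E[a_{t_0}\log a_{t_0}]-\E[a_{t_1}\log a_{t_1}]
\le C\big(\E|\bar S_{t_0}|-\E|\bar S_{t_1}|+t_0^{-\alpha}+(t_1/L^2)^\alpha\big).
\end{equation}
Consequently $\E[\bar\se_0\log(1+\bar\se_0)]\le C$.
\end{proposition}

\pf Write $S=\bar S_t$, $a=a_t$ and $\hat S=S/|S|$. Integration by parts gives
\begin{equation}\label{mono}
\frac d{dt}\int a\log a=-\int\frac{|\nabla a|^2}a,\qquad
\frac d{dt}\int|S|=-\int|S||\nabla\hat S|^2 .
\end{equation}
Let $\delta:=t^{-\alpha}+\sqrt t/L$, where $\alpha$ is admissible in both
Theorem \ref{ell} and Proposition \ref{bal}. For a small constant $c_1>0$, let
$\mathcal B$ be the event that $\bar D_t>c_1a$ or
$\sqrt t\,|\dv S|>\delta^{1/2}a$. These two results give
$\E[a1_{\mathcal B}]\le C\delta^{1/2}$.

Outside $\mathcal B$ we have $\hat S\ge cI$, by Theorem \ref{ell} and
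\eqref{cone}. The identity $\dv S=\hat S\,\nabla|S|+|S|\dv\hat S$ then bounds
$\nabla|S|$, and hence $\nabla a$, by $C(|\dv S|+|S||\nabla\hat S|)$. Therefore
\[
|\nabla a|^2/a\le C|S||\nabla\hat S|^2+C\delta a/t\qquad\text{outside }\mathcal B .
\]
Since $a=\Gamma_t*a_0$ with $a_0>0$, H\"older's inequality gives
$|\nabla a|^4\le a^3(|\nabla\log\Gamma_t|^4\Gamma_t)*a_0$. Thus
$\E[|\nabla a|^4/a^3]\le Ct^{-2}$, and the Cauchy--Schwarz inequality yields
$\E[1_{\mathcal B}|\nabla a|^2/a]\le C\delta^{1/4}/t$. We have shown that
\[
\E\big[|\nabla a|^2/a\big]\le C\,\E\big[|S||\nabla\hat S|^2\big]+C\delta^{1/4}/t .
\]
Integrating over $[t_0,t_1]$ and using \eqref{mono} and translation invariance,
we obtain \eqref{ent}.

For the last assertion take $t_0=1$ and $t_1=L^2$. We have $\bar\se_0\le Ca_1$,
and $a_{L^2}\le C(1+L^{-d}\bar W)$ has bounded moments by \eqref{tail}.
\eop

\subsection{Removal of the time average}

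It remains to exclude short bursts of energy. For this we use its local
conservation. We shall repeatedly use that spatial averages of a uniformly
integrable, translation invariant field are uniformly integrable, uniformly in
the averaging measure. This follows from Jensen's inequality.

\begin{theorem}\label{ui}
The random variables $\se_0$ are uniformly integrable under $\E$ as
$L\to\infty$.
\end{theorem}

\pf Put $\varepsilon_i:=e_i+|p_i|^2$ and
$\vartheta_i:=\varepsilon_i\wedge L\sqrt{\varepsilon_i}$. Formula \eqref{ip}
with $Y_i=\vartheta_ip_i/\langle p_i\rangle$ gives
\begin{equation}\label{flux}
\E\sum_i\vartheta_i|p_i|
\le C\,\E\sum_i\big(\varepsilon_i+L\sqrt{\varepsilon_i}\,|\zeta_i|\big)\le CL^d .
\end{equation}
Let $\phi_c\ge0$ be $\phi$ multiplied by a smooth radial cutoff which equals
$1$ near the origin and vanishes for $|z|\ge r_*$. For $1\le r\le L$ let $h$ be
the periodization of $r^{-d}e^{-\langle y/r\rangle}$, so that
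$|\nabla h|\le h/r$. Define
\begin{gather*}
\mathcal E_r(y):=\sum_ih(x_i-y)\Big(1+\frac{|p_i|^2}2
+\frac12\sum_{z\in\mathcal Z_i}\phi_c(z)\Big),\\
\Phi(b):=K_r\log(1+b/K_r),\qquad K_r:=L^2r^{2-d}.
\end{gather*}

{\it Step 1.} We claim that $\Phi(\mathcal E_r)$ is uniformly integrable for
any choice of $r=r(L)$. Let $\varepsilon_i'\le\varepsilon_i$ be defined as
$\varepsilon_i$, but with short bonds only, and write $h_i=h(x_i)$. For a short
bond $z$ ending at $j$ we have $m(z)\le Cr_j^{-s}$. Hence
$h_i\varepsilon_i'\le C\mathcal E_r$. In $\mathcal A\mathcal E_r$ the terms
containing $\nabla\phi_c$ add up to
$\frac12\sum_{i\ne j}(h_j-h_i)\nabla\phi_c(x_i-x_j)\cdot p_i$. Therefore
\[
|\mathcal A\Phi(\mathcal E_r)|\le\frac Cr\sum_i|p_i|(h_i\varepsilon_i'\wedge K_r)
+C\sum_ih_i|p_i|\sum_{z\in\mathcal Z_i}k(z).
\]
Since $\int\sqrt h\le Cr^{d/2}$, we have
\[
\frac1r\int(h\varepsilon_i\wedge K_r)\,dy
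\le\frac Cr\Big(\varepsilon_i\wedge\sqrt{\varepsilon_iK_rr^d}\Big)\le C\vartheta_i .
\]
On $\mathcal G$ also $\sum_zk(z)\le C(e_i\wedge W^{1/2})\le C\vartheta_i$. So
$\E|\mathcal A\Phi(\mathcal E_r)|\le C$ by \eqref{flux}. The other drift terms
in It\^o's formula, and the rate of the quadratic variation, are bounded by
$C\sum h_i(1+|p_i|^2)$. Consequently
\[
\E|\Phi(\mathcal E_r(u))-\Phi(\mathcal E_r(0))|\le C\sqrt u,\qquad u\le1,
\]
where the argument now denotes time. For each $\delta\in(0,1]$ it follows that
$\Phi(\mathcal E_r)$ is bounded by $\delta^{-1}\bar{\mathcal E}_r$ plus a
non-negative random variable of mean at most $C\sqrt\delta$.

For $1\le K\le L$ we have $|p_i|^2\le K^2e_i+\vartheta_i|p_i|/K$. Since
$h\le Ch*k$, the variable $\bar{\mathcal E}_r$ is bounded by
$CK^2h*\bar\se_0$ plus a non-negative random variable of mean at most $C/K$.
By Proposition \ref{heat} it is uniformly integrable. This proves the claim.

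{\it Step 2.} Take $r=L^{(d-2)/2}$. On the event $W+|p|^2\le M_1L^d$ we have
$\mathcal E_r\le Cr^{-d}L^d=CK_r$, and so
$\mathcal E_r\le C\Phi(\mathcal E_r)$. By \eqref{tail}, $\mathcal E_r$ is
uniformly integrable. If $d=2$, then $r=1$.

If $d=3$, then $\mathcal E_1(y)\le CL^{3/2}\mathcal E_r$ for $|y|\le r$, and
the average of $\mathcal E_1(y)$ over this ball is at most $C\mathcal E_r$.
Hence
\[
\E\big[\mathcal E_11_{\{\mathcal E_1>L^2\}}\big]
\le C\,\E\big[\mathcal E_r1_{\{\mathcal E_r>c\sqrt L\}}\big]\to0 .
\]
On $\{\mathcal E_1\le L^2\}$ we apply Step 1 with $r=1$. Thus $\mathcal E_1$ is
uniformly integrable in both dimensions. By \eqref{g1},
$\se_0\le Ck*\mathcal E_1$, which finishes the proof.
\eop

\section{Convergence to the diffusion equation}\label{conv}

Put $\varrho:=\sum_i\delta_{x_i}$, $\iota_R:=R^{-d}1_{\Lambda_R}$ and
$\rho_R:=\iota_R*\varrho$, where $R\ge1$. Since $\iota_R\le C\iota_R*k$,
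\eqref{g1} and \eqref{st} give
\begin{equation}\label{dom}
|\iota_R*\sigma|+\rho_R^\gamma+P(\rho_R)\le C(1+\iota_R*\se_0).
\end{equation}
By Theorem \ref{ui} these variables are uniformly integrable, uniformly in $R$.

\subsection{Local equilibrium}

\begin{proposition}\label{one}
We have
$\lim_{R\to\infty}\limsup_{L\to\infty}\E|\iota_R*\sigma-P(\rho_R)I|=0$.
The same holds with $\bar\sigma$ in place of $\sigma$.
\end{proposition}

\pf Extend the configuration periodically to $\R^d$. The resulting point
processes are tight. Let $\nu$ be a limit point. By Fatou's lemma it is a
translation invariant law on simple configurations $\omega$, with
$\nu(n(0)^2)\le C$ and $\nu(W(\omega\cap\Lambda_R))\le CR^d$.

Let $v$ be a smooth, compactly supported vector field, and let
$G=g(\langle f_1,\omega\rangle,\dots,\langle f_l,\omega\rangle)$ with
$g\in C_b^\infty$ and $f_j\in C_0^\infty$. We apply \eqref{ix} to
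$X_i=Gv(x_i)$. Let $n'$ be the number of particles in a fixed ball containing
all supports, and let $\zeta'^2$ be the sum of their $|\zeta_i|^2$. Then
$|\partial_\zeta G|\le C\sqrt{n'}\,\zeta'$, $\E\zeta'^2\le CL^{-2}$ and
$n'^2\le CW$. By \eqref{sq},
\[
\E\Big[1_{\mathcal G}\,n'\Big(\sum_iv(x_i)\cdot p_i\Big)^2\Big]
\le C\,\E\big[1_{\mathcal G}\,n'^2(1+\zeta'^2)\big]\le CL^{d-2}.
\]
So the right hand side of \eqref{ix} is $O(L^{d/2-2})$, which tends to zero.
The integrand on the left is $\partial_vG+GB_v$. It is bounded by a multiple of
$\se_0$, hence uniformly integrable. The bonds longer than $b$ contribute
$O(b^{-\kappa})$ in $L^1$, and the rest is continuous at simple configurations.
Therefore
\begin{equation}\label{gibbs}
\nu(\partial_vG+GB_v)=0 .
\end{equation}

As in \cite{AKR98}, this makes $\nu$ a canonical Gibbs measure. We recall the
argument. Let $v$ be supported in $\Lambda_R$. Factors of $G$ built from
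functions $f_j$ which are constant near the support of $v$ are annihilated by
$\partial_v$. By a monotone class argument, \eqref{gibbs} therefore holds
conditionally on $\omega':=\omega\setminus\Lambda_R$ and
$n:=|\omega\cap\Lambda_R|$. Choose $f_1,\dots,f_n$ with disjoint supports in
$\Lambda_R$, from a countable dense family. Take
$G=\prod_j\langle f_j,\omega\rangle$, which is bounded given $n$, and take $v$
constant on one of the supports and zero on the others. We find that the
symmetrized conditional law $\nu'$ solves
$\nabla\nu'=-\nu'\nabla(H+U_{\omega'})$ in the sense of distributions on the
set of distinct $n$-tuples. This set is connected, so
$\nu'=\nu_{R,n,\omega'}$.

By Minkowski's inequality,
\[
\nu(\Theta(\omega'))\le CR^{-d}\int_{\Lambda_R}
\Big(\int_{|z|\ge\operatorname{dist}(y,\partial\Lambda_R)-1}k(z)\,dz\Big)^2dy\to0
\quad\text{as }R\to\infty .
\]
Since $n\le W$, Proposition \ref{vir} shows that
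$R^{-d}\Sigma(\omega\cap\Lambda_R)-P(n/R^d)I\to0$ in $\nu$-probability,
uniformly over all limit points $\nu$. For fixed $R$ this expression is
$\nu$-a.s.\ continuous in $\omega$. Moreover, the difference between
$\iota_R*\sigma$ and $R^{-d}\Sigma$ comes from bonds with an endpoint outside
$\Lambda_R$. Its mean is at most
\[
CL^{-d}\,\E\sum_i\sum_{z\in\mathcal Z_i}m(z)(1\wedge|z|/R)
\le C\int k(z)(1\wedge\langle z\rangle/R)\,dz,
\]
which tends to zero as $R\to\infty$. This gives the first assertion in
probability, and \eqref{dom} gives it in $L^1$.

Finally, translation invariance shows that the change of $\rho_R$ between the
times $0$ and $u\le1$ has mean absolute value at most
$CR^{-1}L^{-d}\,\E\sum_i\int_0^1|p_i|\,du\le C/R$. The second assertion now
follows from the first, the continuity of $P$, and \eqref{dom}.
\eop

\subsection{Replacement of the stress by the pressure}

\begin{theorem}\label{rep}
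We have
\[
\lim_{\epsilon\to0}\limsup_{L\to\infty}
\E\big|\Gamma_{\epsilon L^2}*\sigma-P(\Gamma_{\epsilon L^2}*\varrho)I\big|=0 .
\]
\end{theorem}

\begin{remark}{\rm Where phases coexist, the density may oscillate on
intermediate scales. We only show that the pressure does not.}
\end{remark}

\pf For fixed $R$, $\|q_t-q_t*\iota_R\|_1\to0$ as $t\to\infty$. By Proposition
\ref{one}, the traceless part of $\bar S_{t_0}$ thus tends to zero in $L^1$ as
$L\to\infty$ and then $t_0\to\infty$. Its mean norm bounds
$\E|\bar S_{t_0}|-\E|\bar S_{t_1}|$, because
$\E|\bar S_{t_1}|\ge\E a_{t_1}/\sqrt d=\E a_{t_0}/\sqrt d$.

Take $t_1=t_0+\epsilon L^2/2$ and let $\mathcal D$ be the left hand side of
\eqref{ent}. We have shown that
$\limsup_{t_0\to\infty}\limsup_{L\to\infty}\mathcal D\le C\epsilon^\alpha$. By
translation invariance,
\[
\mathcal D=\E\int\Gamma_{\epsilon L^2/2}(y)\,a_{t_0}(y)
\log\frac{a_{t_0}(y)}{a_{t_1}(0)}\,dy .
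\]
The inequalities of Pinsker and Cauchy--Schwarz give
$\int\Gamma_{\epsilon L^2/2}(y)\E|a_{t_0}(y)-a_{t_1}(0)|\,dy\le C\sqrt{\mathcal D}$.
Write $\Gamma=\Gamma_{\epsilon L^2}$. Using the last bound at two independent
points, we get
\[
\int\Gamma(y)\,\E|a_{t_0}(y)-a_{t_0}(0)|\,dy\le C\sqrt{\mathcal D}.
\]
This remains true for $\iota_R*a_{t_0}$ in place of $a_{t_0}$. For fixed $t_0$
we have $\|\iota_R-\iota_R*q_{t_0}\|_1\to0$ as $R\to\infty$. So Proposition
\ref{one} implies
\begin{equation}\label{two}
\limsup_{R\to\infty}\limsup_{L\to\infty}
\int\Gamma(y)\,\E|P(\rho_R(y))-P(\rho_R(0))|\,dy\le C\epsilon^{\alpha/2}.
\end{equation}

We need an elementary fact. Let $Y_j\ge0$ be random variables bounded in
$L^\gamma$, with ${\mathbb E}|P(Y_j)-c_j|\to0$ for some constants $c_j$. Then
${\mathbb E}P(Y_j)-P({\mathbb E}Y_j)\to0$. Indeed, along a subsequence
$c_j\to c_\infty$ and $Y_j\to Y$ in law. The variable $Y$ takes values in the
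interval $P^{-1}(c_\infty)$, which therefore contains
${\mathbb E}Y=\lim{\mathbb E}Y_j$.

We apply this, for each configuration, to $\rho_R(y)$ with $y$ distributed
according to $\Gamma$. By \eqref{two} and \eqref{dom},
$\Gamma*P(\rho_R)-P(\Gamma*\rho_R)$ tends to zero in probability, and hence in
$L^1$, as $L\to\infty$, $R\to\infty$ and $\epsilon\to0$ in this order. By
Proposition \ref{one} the same is true of
$\Gamma*\iota_R*\sigma-P(\Gamma*\rho_R)I$. Finally,
$\|\Gamma-\Gamma*\iota_R\|_1\to0$ as $L\to\infty$, and $\Gamma*\varrho$,
$\Gamma*\rho_R$ are bounded by a constant depending on $\epsilon$. So
$\iota_R$ may be removed.
\eop

\subsection{Tightness and identification of the limit}

\begin{lemma}\label{uniq}
For $\rho_0\in L^2$ there is at most one weak solution of \eqref{pde}.
\end{lemma}

\pf We use the classical $H^{-1}$ argument. Let
$\rho^\epsilon=\Gamma_\epsilon*\pi$ and $\bar\rho=\int\rho_0$. Then
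\[
\frac12\frac d{d\tau}\|\rho^\epsilon-\bar\rho\|_{H^{-1}}^2
=-\int(\rho^\epsilon-\bar\rho)\,\Gamma_\epsilon*P(\rho).
\]
Since $0\le P(\rho)\in L^1$, Fatou's lemma gives $\iint\rho P(\rho)<\infty$. By
Proposition \ref{vir}(i), $\rho\in L^{\gamma+1}$ and
$P(\rho)\in L^{(\gamma+1)/\gamma}$. For two solutions we may therefore let
$\epsilon\to0$ in the corresponding identity for their difference. We obtain
\[
\frac12\|\pi_\tau-\tilde\pi_\tau\|_{H^{-1}}^2
=-\int_0^\tau\!\!\int(\rho-\tilde\rho)(P(\rho)-P(\tilde\rho))\le0 .
\]
\eop

\noindent{\bf Proof of Theorem \ref{main}:} We return to the original process,
with expectation ${\mathbb E}$. Put
$\tilde\sigma:=\sigma+\sum_i(p_i\otimes p_i-I)\delta_{x_i}$. It\^o's formula
for $L^{-d-1}\sum_iv(x_i/L)\cdot p_i$ gives
\begin{equation}\label{ito}
\mathcal J_\tau^L(v)=\int_0^\tau L^{-d}\int(\nabla v)(y/L):
\tilde\sigma_{L^2\tau'}(dy)\,d\tau'+\mathcal R_\tau .
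\end{equation}
The remainder $\mathcal R$ consists of a martingale with variance $O(L^{-d})$
and of boundary terms bounded by $CL^{-d/2-1}\sup_{u\le TL^2}|p(u)|$. By
\eqref{energy}, \eqref{tail} and Doob's inequality,
${\mathbb E}\sup|p|^4\le CL^{2d}$ on each unit time interval. Hence
${\mathbb E}\sup_{u\le TL^2}|p|^4\le CL^{2d+2}$, and
${\mathbb E}\sup_\tau|\mathcal R_\tau|\le CL^{-1/2}$.

The integrand in \eqref{ito} is at most $C\|\nabla v\|_\infty L^{-d}(W+|p|^2)$,
which is bounded in $L^2$. Moreover,
$\langle\psi,\pi_\tau^L-\pi_0^L\rangle=\mathcal J^L_\tau(\nabla\psi)$, and the
total masses are bounded. So the laws of $\pi^L$ are tight on the space of
weakly continuous measure-valued paths.

Replacing $\nabla v$ by $\Gamma_\epsilon*\nabla v$ in the integral in
\eqref{ito} causes an error which vanishes with $\epsilon$, uniformly in $L$.
The integrand then becomes
$\int_{\T_1}\nabla v(x):(\Gamma_{\epsilon L^2}*\tilde\sigma)(Lx)\,dx$. Theorem
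\ref{rep} and \eqref{herm} give
\begin{equation}\label{cur}
\lim_{\epsilon\to0}\limsup_{L\to\infty}{\mathbb E}\sup_{\tau\le T}
\Big|\mathcal J^L_\tau(v)-\int_0^\tau\!\!\int P(\Gamma_\epsilon*\pi^L)\dv v\Big|=0 .
\end{equation}

Let $\pi$ be a limit in law of $\pi^L$ along a subsequence. From
$\int n^\gamma\le CW$, Jensen's inequality and \eqref{tail} we get
${\mathbb E}\|\Gamma_\epsilon*\pi_\tau\|_\gamma^\gamma\le C$ for all $\epsilon$
and $\tau$. Thus $\rho_0\in L^\gamma$, and almost surely $\pi=\rho\,dx$ with
$\rho\in L^\gamma([0,T]\times\T_1)$. By Proposition \ref{vir}(i),
$P(\Gamma_\epsilon*\pi)\to P(\rho)$ in $L^1$ as $\epsilon\to0$. For fixed
$\epsilon$, the double integral in \eqref{cur} is a continuous function of the
path. Taking $v=\nabla\psi$, we see that $\pi$ is almost surely a weak
solution. By Lemma \ref{uniq} it is the unique one, so $\pi^L\to\pi$ in
probability. The convergence of the current now follows from \eqref{cur}.
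\eop

\begin{appendix}

\section{Proof of the virial theorem}\label{appA}

\noindent{\bf Proof of Proposition \ref{vir}:} Write $\rho_n=n/R^d$ and let
$R\ge1$. Placing the points in small balls around a grid of mesh comparable to
$\rho_n^{-1/d}$, and using \eqref{pack}, gives the first of the following
bounds. The second comes from \eqref{g3} and $n!\ge(n/e)^n$:
\begin{align*}
R^{-d}\log Z(\Lambda_R,n)&\ge-\rho_n\log\rho_n-C(\rho_n+\rho_n^\gamma),\\
R^{-d}\log\frac1{n!}\int_{\Lambda_R^n\cap\{W\ge bR^d\}}e^{-H}
&\le-\rho_n\log\rho_n+C\rho_n-cb,\qquad b\ge0 .
\end{align*}
By \eqref{g1}, $W\ge cR^d\rho_n^\gamma$ on all of $\Lambda_R^n$. Hence
$c\rho^\gamma-C\le F(\rho)\le C(1+\rho^\gamma)$ and $F(0+)=0$. Also,
\eqref{tl} extends to $\rho=0$ with $F(0):=0$, since the same bounds hold for
parallelepipeds. Furthermore, if $\rho_n$ stays bounded, there is $M'$ such
that $\{W\le M'R^d\}$ carries at least half of $Z(\Lambda_R,n)$.

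Let $Q$ be a symmetric matrix with $|Q|\le1$, let $|\theta|\le1/2$, and put
$O_\theta=I+\theta Q$. By Taylor's formula and (DB),
\[
\big|H(O_\theta y)-n\log\det O_\theta-H(y)+\theta\,Q:\Sigma(y)\big|
\le C\theta^2W(y).
\]
A change of variables gives, for every measurable
$\mathcal U\subset\Lambda_R^n\cap\{W\le MR^d\}$,
\begin{equation}\label{deform}
Z(O_\theta\Lambda_R,n)\ge\frac{e^{-CM\theta^2R^d}}{n!}
\int_{\mathcal U}e^{-H+\theta Q:\Sigma}.
\end{equation}
If $\rho_n\to\rho$, then by \eqref{tl}
\[
-R^{-d}\log Z(O_\theta\Lambda_R,n)\to
g(\theta):=\det O_\theta\;F(\rho/\det O_\theta).
\]

(i) Take $Q=I/d$ and $\mathcal U=\{W\le M'R^d\}$. Multiplying \eqref{deform}
for $\theta$ and $-\theta$ and using the Cauchy--Schwarz inequality, we get
$g(\theta)+g(-\theta)-2g(0)\le C_\rho\theta^2$. So the convex function
$b\mapsto bF(\rho/b)$ has no corner at $b=1$. Hence $F$ is differentiable at
every $\rho>0$, and, being convex, it is $C^1$. Convexity and $F(0)=0$ show
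that $P$ is non-negative and non-decreasing, and that for $0<b<1$
\[
\frac{bF(\rho)-F(b\rho)}{1-b}\le P(\rho)\le F(2\rho)-2F(\rho).
\]
The upper bound gives $P(0+)=0$ and $P\le C(1+\rho^\gamma)$. The lower bound,
with a small fixed $b$, gives $P\ge c\rho^\gamma-C$.

(ii) By (i), $g'(0)=-P(\rho)\tr Q$. This holds for $\rho=0$ as well. Let
\[
\mathcal U=\{W\le MR^d,\ Q:(R^{-d}\Sigma-P(\rho)I)\ge\eta'\},\qquad\eta'>0 .
\]
For small $\theta>0$, \eqref{deform} yields
\begin{equation}\label{ld}
\limsup R^{-d}\log\frac1{n!}\int_{\mathcal U}e^{-H}
\le-F(\rho)-\theta\eta'+o(\theta)<-F(\rho).
\end{equation}
It remains to include the boundary condition. By \eqref{g1} and the
Cauchy--Schwarz inequality,
\[
\sum_i\sum_{x\in\omega}k(y_i-x)\le C\big(W(y)R^d\,\Theta(\omega)\big)^{1/2}.
\]
Since $\phi\ge-Ck$, we have $U_\omega\ge-o(R^d)$ on $\mathcal U$. Since
$|\phi(z)|\le Ck(z)$ for $|z|\ge1$, we have $U_\omega\le o(R^d)$ on
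$\Lambda_{R-2}^n\cap\{W\le M'R^d\}$. The latter bound gives
\[
\frac1{n!}\int_{\Lambda_R^n}e^{-H-U_\omega}\ge e^{-R^dF(\rho)-o(R^d)} .
\]
Together with \eqref{ld}, this shows that $\nu_{R,n,\omega}(\mathcal U)\to0$.
Finitely many sets of this form cover the event in (ii).
\eop

\section{Proof of the estimate for high energies}\label{appB}

\noindent{\bf Proof of Proposition \ref{close}:} Define $\ell_*$ by
$\ell_*^{s+1/8}L^{d-1}=1$. Then $\ell_*^{1/16}=L^{-\alpha_0}$ and
$\ell_*^{-s}=L^{-\alpha_0}E_*$. The main step is to show that
\begin{equation}\label{count}
\ell^{-s}\,\E\,\#\{j:r_j\le\ell\}\le CL^d\ell^{1/16},\qquad
L^{-3/2}\le\ell\le\ell_* .
\end{equation}

Put $R:=L\sqrt\ell\in[1,L/8]$ and $\eta:=1/(16(s+1))$. Let $\chi$ be a smooth
non-increasing function equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. On
$\T_L$, with $|y|$ the distance to the origin, define
\begin{gather*}
v(y):=y|y|^{\eta-1}\chi(|y|/R),\qquad J(y):=\sum_ip_i\cdot v(x_i-y),\\
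w(y):=\sum_j\chi(r_j/\ell)\,\ell^{-d}\chi(|y-x_j|/\ell).
\end{gather*}
We apply \eqref{dyn} to $X_i=(v*w)(x_i)$, for which $p\cdot X=\int wJ\,dy$. Let
$\mathcal I:=\{j:r_j\le2\ell\}$. By \eqref{g1}, on $\mathcal G$ the set
$\mathcal I$ has at most $n_*:=C\ell^sL^d$ elements, and every ball of radius
$2R$ contains at most $C(R^dW)^{1/2}\le N_*:=CL^d\ell^{d/4}$ particles. Since
$|X_i|\le CR^\eta n_*$ there, we obtain
\begin{equation}\label{b1}
\E\int w\,\mathcal AJ\,dy\le\E\int|J||\mathcal Aw|\,dy+CR^\eta n_*L^{d-1}.
\end{equation}

{\it The left hand side of \eqref{b1}.} Fix $y$ outside all bonds, and put
$\omega:=|\cdot-y|^{\eta-1}$. Up to an error $O(R^{\eta-1})$, the matrix
$\nabla v(\cdot-y)$ lies between $\eta\omega I$ and $\omega I$. Now
$\mathcal AJ(y)$ is the integral of this matrix against
$\sum_ip_i\otimes p_i\,\delta_{x_i}+A+\sigma'$, where $\sigma'$ is the stress
of the long bonds. The first two measures are positive semi-definite. Hence
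\[
\mathcal AJ(y)\ge\eta\int\omega\,d\tr A-C\int\omega\,d|\sigma'|
-CR^{\eta-1}(W+|p|^2).
\]
The weight $q:=k*\omega$ satisfies $c(1\wedge\omega)\le q\le C\omega$. The
singularity of $\omega$ is integrable along lines. So the average of $\omega$
over a long bond is at most $C$ times that of $q$. By \eqref{st},
\[
\int\omega\,d|\sigma'|\le\epsilon\int\omega\,d\tr A+C_\epsilon L^{d-1+\eta}.
\]
If $w(y)>0$, some bond of length at most $2\ell$ lies within distance $4\ell$
of $y$, and then $\int\omega\,d\tr A\ge c\ell^{\eta-1-s}$. Choosing $\epsilon$
small and integrating against $w$, we get
\begin{equation}\label{b2}
\E\int w\,\mathcal AJ\,dy\ge c\,\ell^{\eta-1-s}\,\E\,\#\{j:r_j\le\ell\}
-CR^{\eta-1}n_*L^d .
\end{equation}

{\it The right hand side of \eqref{b1}.} The nearest neighbour of a particle of
$\mathcal I$ belongs to $\mathcal I$, and a particle is the nearest neighbour
of boundedly many others. Therefore, almost everywhere,
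\[
|\mathcal Aw(y)|\le C\ell^{-1}\sum_{j\in\mathcal I}|p_j|\,
\ell^{-d}1_{\{|y-x_j|\le4\ell\}} .
\]
The event $\mathcal G$ and the set $\mathcal I$ depend only on the positions.
So \eqref{sq} and $\E|\zeta|^2\le CL^{d-2}$ give
\begin{gather*}
\E\Big[1_{\mathcal G}\sum_{j\in\mathcal I}|p_j|^2\Big]\le C(n_*+L^{d-2}),\\
\E\Big[1_{\mathcal G}\sum_{j\in\mathcal I}\ell^{-d}
\int_{|y-x_j|\le4\ell}J(y)^2dy\Big]\le CR^{2\eta}n_*N_*L^{d-2}.
\end{gather*}
By the Cauchy--Schwarz inequality,
\begin{equation}\label{b3}
\E\int|J||\mathcal Aw|\,dy
\le C\ell^{-1}R^\eta(n_*+L^{d-2})^{1/2}(n_*N_*L^{d-2})^{1/2}.
\end{equation}

Combining \eqref{b1}--\eqref{b3} and multiplying by $\ell^{1-\eta}L^{-d}$, we
find
\[
L^{-d}\ell^{-s}\,\E\,\#\{j:r_j\le\ell\}\le C\Big(\frac R\ell\Big)^{\eta}
\Big(\ell^{s+1/2}L^{d-1}+\ell^{s+d/8}L^{d-1}+\ell^{s/2+d/8}L^{d-2}\Big).
\]
We have $\ell^sL^{d-1}\le\ell^{-1/8}$, and $L^{d-2}\le L^{(d-1)/2}$ because
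$d\le3$. Thus each of the three terms is at most $\ell^{1/8}$. Moreover,
$(R/\ell)^\eta\le\ell^{-(s+1)\eta}=\ell^{-1/16}$. This proves \eqref{count}.

On $\mathcal G$ no particle has $r_j\le2L^{-3/2}$. Summing \eqref{count} over
dyadic values of $\ell$ therefore gives
\[
\E\sum_{r_j\le\ell_*}r_j^{-s}\le CL^{d-\alpha_0}.
\]
By \eqref{pack}, bonds whose two endpoints have $r_j>\ell_*$ contribute at most
$C\ell_*^{-s}$ to any $e_i$. We charge every other bond to an endpoint with the
smaller $r_j$, as in the proof of Lemma \ref{geo}. This shows that
\[
\sum_i(e_i-C\ell_*^{-s})_+\le C\sum_{r_j\le\ell_*}r_j^{-s}.
\]
Finally, $e(1\wedge e/E_*)\le2C\ell_*^{-s}e/E_*+2(e-C\ell_*^{-s})_+$ for all
$e\ge0$. Since $\ell_*^{-s}/E_*=L^{-\alpha_0}$ and $\E W\le CL^d$, the
proposition follows.
\eop

\end{appendix}

\begin{thebibliography}{GKLR03}

\bibitem[AKR98]{AKR98} S.~Albeverio, Yu.~G.~Kondratiev, and M.~R\"ockner.
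Analysis and geometry on configuration spaces: the Gibbsian case.
{\it J. Funct. Anal.} 157 (1998), 242--291.

\bibitem[BL99]{BL99} P.~Butt\`a and J.~L.~Lebowitz.
Hydrodynamic limit of Brownian particles interacting with short- and long-range
forces. {\it J. Stat. Phys.} 94 (1999), 653--694.

\bibitem[DR16]{DR16} G.~De~Philippis and F.~Rindler.
On the structure of $\mathcal A$-free measures and applications.
{\it Ann. of Math.} 184 (2016), 1017--1039.

\bibitem[Fi64]{Fi64} M.~E.~Fisher. The free energy of a macroscopic system.
{\it Arch. Rational Mech. Anal.} 17 (1964), 377--410.

\bibitem[FLR20]{FLR20} F.~Flandoli, M.~Leocata, and C.~Ricci.
On the macroscopic limit of Brownian particles with local interaction.
arXiv:2006.01781, 2020.

\bibitem[GKLR03]{GKLR03} M.~Grothaus, Yu.~G.~Kondratiev, E.~Lytvynov, and
M.~R\"ockner. Scaling limit of stochastic dynamics in classical continuous
systems. {\it Ann. Probab.} 31 (2003), 1494--1532.

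\bibitem[GPV88]{GPV88} M.~Z.~Guo, G.~C.~Papanicolaou, and S.~R.~S.~Varadhan.
Nonlinear diffusion limit for a system with nearest neighbor interactions.
{\it Comm. Math. Phys.} 118 (1988), 31--59.

\bibitem[GR26]{GR26} L.~Gennaioli and F.~Rindler.
Concentration phenomena and the Vanishing Mass Conjecture.
arXiv:2608.20899, 2026.

\bibitem[Mo68]{Mo68} C.~S.~Morawetz.
Time decay for the nonlinear Klein--Gordon equation.
{\it Proc. Roy. Soc. London Ser. A} 306 (1968), 291--296.

\bibitem[OV91]{OV91} S.~Olla and S.~R.~S.~Varadhan.
Scaling limit for interacting Ornstein--Uhlenbeck processes.
{\it Comm. Math. Phys.} 135 (1991), 355--378.

\bibitem[Ru69]{Ru69} D.~Ruelle. {\it Statistical Mechanics: Rigorous Results.}
Benjamin, New York, 1969.

\bibitem[Ru70]{Ru70} D.~Ruelle.
Superstable interactions in classical statistical mechanics.
{\it Comm. Math. Phys.} 18 (1970), 127--159.

\bibitem[Se18]{Se18} D.~Serre.
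Divergence-free positive symmetric tensors and fluid dynamics.
{\it Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 35 (2018), 1209--1234.

\bibitem[Tr02]{Tr02} C.~Tremoulet.
Hydrodynamic limit for interacting Ornstein--Uhlenbeck particles.
{\it Stochastic Process. Appl.} 102 (2002), 139--158.

\bibitem[Uc00]{Uc00} K.~Uchiyama.
Pressure in classical statistical mechanics and interacting Brownian particles
in multi-dimensions. {\it Ann. Henri Poincar\'e} 1 (2000), 1159--1202.

\bibitem[Va91]{Va91} S.~R.~S.~Varadhan.
Scaling limits for interacting diffusions.
{\it Comm. Math. Phys.} 135 (1991), 313--353.

\bibitem[Ya91]{Ya91} H.-T.~Yau.
Relative entropy and hydrodynamics of Ginzburg--Landau models.
{\it Lett. Math. Phys.} 22 (1991), 63--80.

\end{thebibliography}

\end{document}
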